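# The transition threshold of three-dimensional Couette flow in an infinite channel is below one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that plane Couette flow between no-slip walls, in $\mathbb R\times(-1,1)\times\mathbb T$ and in $\mathbb R\times(-1,1)\times\mathbb R$, is asymptotically stable under $H^2$ perturbations of size $c\,\nu^{5/6}(\log(e/\nu))^{-1/2}$, where $\nu$ is the viscosity. This confirms the conjecture of Chen, Wei and Zhang that the threshold exponent in the infinite channel is strictly less than $1$.

## 1. Introduction

Let $I=(-1,1)$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $\Omega$ be the *channel* $\mathbb R\times I\times\mathbb T$ or the *layer* $\mathbb R\times I\times\mathbb R$. A perturbation $u$ of the Couette flow $ye_1$ solves
$$\partial_tu-\nu\Delta u+y\partial_xu+u_2e_1+u\cdot\nabla u+\nabla p=0,\quad \operatorname{div}u=0,\quad u|_{y=\pm1}=0,\quad u(0)=u^0. \tag{1.1}$$
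The transition threshold problem [12] asks for the smallest $\gamma$ such that perturbations of size $c\nu^\gamma$ remain small and decay.

**Previous results.** For perturbations periodic in $x$, the best known exponent is $1$.

- On $\mathbb T\times\mathbb R\times\mathbb T$, Bedrossian, Germain and Masmoudi obtained $\gamma\le1$ in Gevrey classes and $\gamma\le3/2$ in Sobolev spaces [1, 2]. Wei and Zhang [13] obtained $\gamma\le1$ in $H^2$.
- Chen, Wei and Zhang [5] obtained $\gamma\le1$ in $H^2$ on $\mathbb T\times I\times\mathbb T$ with no-slip walls.
- Chen, Yang and Yu [6] obtained $\gamma\le1$ on $\mathbb T\times\mathbb R^2$ under a low-frequency condition.

In Remark 4 after their Theorem 1.1, Chen, Wei and Zhang pose the problem on $\mathbb R\times I\times\mathbb T$ and write: "we conjecture that the threshold may be strictly less than 1 in this case." I know of no earlier result on this conjecture.

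In the layer, Romanov [10] proved stability without a quantitative threshold. Kreiss, Lundbladh and Henningson [7] obtained $\gamma\le21/4$. Liefvendahl and Kreiss [8] improved this to $H^4$ data of size $\nu^3$ for $u_1,u_3$ and $\nu^4$ for $u_2$. Both bounds start from resolvent estimates supported by numerical computation.

In two dimensions with no-slip walls, $\gamma\le1/2$ is due to Chen, Li, Wei and Zhang [4] on $\mathbb T\times I$, and to Chen, Li and Miao [3] on $\mathbb R\times I$.

**Theorem.** *There are absolute constants $c,C>0$ with the following property. Let $\Omega$ be the channel or the layer, let $0<\nu\le1$, and let $u^0\in H^2\cap H^1_0(\Omega)$ be divergence free with*
$$\varepsilon:=\|u^0\|_{H^2}\le c\,\nu^{5/6}\big(\log(e/\nu)\big)^{-1/2}.$$
*Then (1.1) has a unique global strong solution $u\in C([0,\infty);H^1_0)\cap L^2(0,\infty;H^2)$, and*
$$\|u(t)\|_{L^\infty}\le C\nu^{-1/2}e^{-c\nu t}\varepsilon,\qquad \|u(t)\|_{L^2}\le C\nu^{-1}e^{-c\nu t}\varepsilon,$$
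$$\|(u_2,u_3)(t)\|_{L^\infty}\le C\nu^{-1/6}(1+\nu^{1/3}t)^{-3/4}e^{-c\nu t}\varepsilon .$$

Thus $\gamma\le5/6$ in both domains, and the flow stays within $O(\nu^{1/3})$ of Couette flow in $L^\infty$. No localization or low-frequency condition is imposed. I do not claim that $5/6$ is optimal.

**Method.** The starting point is the long-wave idea of Chen, Li and Miao [3]. Wirtinger's inequality controls streamwise frequencies up to an explicit multiple of $\nu$, and Romanov's bound for the Airy function controls all higher ones. We extend this dichotomy uniformly to oblique waves, using Squire's reduction [11] and the boundary-corrector decomposition of [4].

Lift-up amplifies the streamwise frequency $k$ by about $(\nu+|k|)^{-1}$. The $L^2(dk)$ norm of this factor is only of order $\nu^{-1/2}$, which explains the gain over the periodic case. The resulting streaks are still too large to treat as a forcing term. We remove them by a change of coordinates depending on all three space variables. It is inspired by the streak-adapted coordinates of [1, 2] and the good unknown of [13].

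Implicit constants are absolute unless stated otherwise.

## 2. Adapted coordinates

Write the physical wall-normal variable as $Y=y-\theta(t,x,y,z)$, where $\theta=0$ on the walls. Set
$$\mathcal L=\partial_t+y\partial_x-\nu\Delta,\qquad b=\nabla\theta,\qquad J=1-b_2,\qquad \tilde b=b/J.$$
The physical gradient becomes $D=\nabla+\tilde b\,\partial_y$, and the physical time derivative becomes $\partial_t+J^{-1}\theta_t\partial_y$. The subscript $h$ denotes components $1,3$. In this section $\alpha\in\{1,3\}$, and repeated indices are summed.

Write the total velocity as $ye_1+q$, so that the perturbation is $q+\theta e_1$. Define
$$V_\alpha=Jq_\alpha,\qquad V_2=q_2+b_\alpha q_\alpha. \tag{2.1}$$
Direct differentiation gives $J\,D\cdot(q+\theta e_1)=\operatorname{div}V+\partial_x\theta$.

We fix the coordinates by requiring $\mathcal L\theta+V_2=0$. The coefficient of $\partial_y$ in the material derivative is then
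$$J^{-1}(\theta_t+y\theta_x+V_2)=\nu J^{-1}\Delta\theta.$$
Hence the material derivative minus $\nu D\cdot D$ equals $\mathcal D=\mathcal L+q_h\cdot\nabla_h-\mathcal K$, where
$$\mathcal K=\nu\big(2\tilde b\cdot\nabla\partial_y+|\tilde b|^2\partial_y^2\big)+\psi\,\partial_y,\qquad \psi=\nu\big(J^{-2}b\cdot\nabla b_2+\tilde b\cdot\partial_y\tilde b\big).$$
Since $\mathcal Dy=-\psi$, the momentum equation is
$$\mathcal Dq+Dp-\psi e_1=0. \tag{2.2}$$

The equation for $\theta$ and incompressibility give $\mathcal Lb_\alpha=-\partial_\alpha V_2$ and $\mathcal LJ=-\operatorname{div}_hV_h$. Apply $\mathcal L$ to $V_\alpha$ and $\mathcal D$ to $V_2$ in (2.1), using
$$\mathcal D(FG)=F\mathcal DG+G\mathcal DF-2\nu DF\cdot DG.$$
With $P=\nabla p$, we obtain
$$\begin{gathered}\mathcal LV+P=f,\qquad \mathcal L\theta+V_2=0,\qquad \operatorname{div}V+\partial_x\theta=0,\\ (V,\theta)|_{y=\pm1}=0,\qquad (V,\theta)(0)=(u^0,0).\end{gathered} \tag{2.3}$$
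Here $f=f^V+f^P$, with
$$\begin{aligned}
f^V_\alpha&=-\operatorname{div}_h(V_hV_\alpha/J)+J\mathcal Kq_\alpha+2\nu\nabla b_2\cdot\nabla q_\alpha+\delta_{\alpha1}J\psi,\\
f^V_2&=-2q_h\cdot\nabla_hV_2+q_\alpha\,q_h\cdot\nabla_hb_\alpha+\mathcal KV_2-q_\alpha\mathcal Kb_\alpha-2\nu Db_\alpha\cdot Dq_\alpha+b_1\psi,\\
f^P&=b_2P-bP_2-(b\cdot P)e_2-J^{-1}|b|^2P_2e_2 .
\end{aligned} \tag{2.4}$$

The computation is reversible. If the second and third equations of (2.3) hold, then $\mathcal LV+P-f$ is the image of the left side of (2.2) under the linear map $q\mapsto V$ in (2.1). This map is invertible when $J\neq0$.

## 3. Notation and scalar estimates

Let $\xi=(k,l)$ be the frequency dual to $(x,z)$. In the channel, $dl$ is counting measure on $\mathbb Z$. We discard the null set $k=0$. Put
$$\eta=|\xi|,\quad \Lambda=(1+\eta^2)^{1/2},\quad n=(1+|k|/\nu)^{1/3},\quad N=n+\Lambda,\quad \lambda=c_0\nu n^2,$$
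where $c_0>0$ is a small absolute constant. Always $|k|\le\nu N^3$. If $|k|\lesssim\nu\Lambda^3$ then $N\simeq\Lambda$, and if $|k|\ge\nu\Lambda^3$ then $|k|\simeq\nu N^3$.

We write $\hat F$ for the Fourier transform of $F$ in $(x,z)$ **multiplied by $e^{\lambda t}$**. Then $\nabla$ becomes $(ik,\partial_y,il)$ and $\mathcal L$ becomes $\partial_t+A$, where
$$A=-\nu(\partial_y^2-\eta^2)+iky-\lambda .$$

In Sections 3 and 4 we fix $\xi$ and omit hats. Primes denote $\partial_y$, $\|\cdot\|$ is the $L^2(I)$ norm, and $L^pL^q=L^p(0,\infty;L^q(I))$. Define
$$\|g\|_H^2=\|g'\|^2+\Lambda^2\|g\|^2,\qquad [g]=\|g''\|+N\|g'\|+N^2\|g\|,$$
$$\|g\|_X=\sup_t\big(\|g\|+N^{-1}\|g'\|\big)+\nu^{1/2}N^{-1}\big\|[g]\big\|_{L^2_t},$$
$$\|f\|_{\mathcal F}=\inf_{f=f^a+f^b}\big(\|f^a\|_{L^2L^2}+N^{-1}\|f^b\|_{L^2H}\big).$$
The space $H$ is $H^1(I)$ without boundary conditions, and $H^*$ is its dual. Elements of $X$ are continuous in $t$ with values in $H$. Note that
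$$\|g\|_{L^\infty}\lesssim\Lambda^{-1/2}\|g\|_H,\qquad \|f\|_{L^2L^2}\le N\Lambda^{-1}\|f\|_{\mathcal F}. \tag{3.1}$$

**Lemma 1.** *Let $\operatorname{Re}s\ge0$, $g\in H^2\cap H^1_0$ and $h=(A+s)g$. Then*
$$\nu[g]+\|(ky+\operatorname{Im}s)g\|\lesssim\|h\|,\qquad \nu[g]\lesssim B:=(N\Lambda)^{-1/2}\|h\|_H .$$

*Proof.* For the first bound we may take $\lambda=0$, since $\lambda\le c_0\nu N^2$ can then be absorbed. Let
$$S=-\nu(\partial_y^2-\eta^2)+\operatorname{Re}s,\qquad r=ky+\operatorname{Im}s,\qquad M^2=\|Sg\|^2+\|rg\|^2.$$
Integration by parts gives
$$\nu\|g'\|^2\le\|h\|\|g\|,\qquad |k|\|g\|^2\le2\|rg\|\|g'\|,\qquad M^2\le\|h\|^2+2\nu|k|\|g\|\|g'\| .$$
The first two inequalities yield $\nu k^2\|g\|^3\le4M^2\|h\|$, and then $\nu|k|\|g\|\|g'\|\le2M\|h\|$. Thus $M\lesssim\|h\|$ and $(\nu k^2)^{1/3}\|g\|\lesssim\|h\|$. Since $\|Sg\|\gtrsim\nu(\|g''\|+\Lambda^2\|g\|)$ and $\|g'\|^2\le\|g\|\|g''\|$, the first bound follows. In particular $A+s$, with Dirichlet conditions, is invertible.

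The second bound follows from the first if $N\simeq\Lambda$, so assume $|k|\simeq\nu N^3$. By Cauchy–Schwarz,
$$\|g\|_{L^1}\le\|(|r|+\nu N^2)g\|\,\|(|r|+\nu N^2)^{-1}\|\lesssim\nu^{-1}N^{-5/2}\|h\|.$$
The same holds for the adjoint. Duality and (3.1) give $\nu N^2\|g\|\lesssim N^{-1/2}\|h\|_{L^\infty}\lesssim B$. Integrating by parts and keeping the boundary terms, we also have
$$|\langle h,g''\rangle|\lesssim B\Big(N\|g'\|+(N\|g'\|\|g''\|)^{1/2}\Big). \tag{3.2}$$
Testing the equation with $-g''$ gives
$$\nu\|g''\|^2\lesssim\nu N^2\|g'\|^2+\nu N^3\|g\|\|g'\|+|\langle h,g''\rangle| .$$
Write $\nu\|g''\|=\tau B$. Then $\nu N\|g'\|\lesssim\tau^{1/2}B$, so $\tau^2\lesssim\tau+\tau^{1/2}+\tau^{3/4}$. Hence $\tau\lesssim1$. ∎

**Lemma 2.** *If $(\partial_t+A)g=h^a+h^b$, $g(t,\pm1)=0$ and $g(0)=g_0\in H^1_0$, then*
$$\|g\|_X\lesssim\|g_0\|+N^{-1}\|g_0'\|+\nu^{-1/2}N^{-1}\|h^a\|_{L^2L^2}+(\nu N^3\Lambda)^{-1/2}\|h^b\|_{L^2H}.$$

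*Proof.* Let $G=e^{\nu t(\partial_y^2-N^2)}g_0$, with Dirichlet conditions, and let $g^0=e^{-ikyt}G$. Then $[g^0]\lesssim(1+\nu N^2t)^2[G]$ and $\|(\partial_t+A)g^0\|\lesssim\nu([G]+[g^0])$. Expanding $G$ in a sine series gives
$$\|g^0\|_X+\nu^{-1/2}N^{-1}\|(\partial_t+A)g^0\|_{L^2L^2}\lesssim\|g_0\|+N^{-1}\|g_0'\|.$$
So we may assume $g_0=0$. We may also assume $h^b=0$ unless $|k|\simeq\nu N^3$, because $h^b$ can be included in $h^a$ when $N\simeq\Lambda$.

Lemma 1 and Plancherel's theorem in time bound $\|[g]\|_{L^2_t}$. Testing with $-g''$ and using (3.2) gives
$$\tfrac d{dt}\|g'\|^2\lesssim\nu[g]^2+\nu^{-1}\big(\|h^a\|^2+(N\Lambda)^{-1}\|h^b\|_H^2\big),$$
which bounds $\sup_t\|g'\|$.

Finally, let $T=(\nu N^2)^{-1}$ and $t_0\le t\le t_0+T$. Integrating the equation for $e^{ikyt}g$ gives
$$\|g(t_0)\|\lesssim\|g(t)\|+T^{1/2}\big(\nu\|[g]\|_{L^2_t}+\|h^a\|_{L^2L^2}\big)+\|\tilde h(-ky,y)\|_{L^2_y},$$
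where $\tilde h(\cdot,y)$ is the Fourier transform in time of $\mathbf 1_{[t_0,t]}h^b$. By (3.1), $|\tilde h(-ky,y)|\lesssim\Lambda^{-1/2}\|\tilde h(-ky,\cdot)\|_H$. So the last term is $\lesssim(|k|\Lambda)^{-1/2}\|h^b\|_{L^2H}$. Averaging over $t$ completes the proof. ∎

## 4. The linear system

### 4.1 The long-wave dichotomy

Call $\xi$ *viscous* if $|k|\le\nu\max(15,\frac{11}4\eta^3)$. In that case $N\simeq\Lambda$.

Let $\phi\in H^2_0(I)$. Then $\phi'$ is periodic with mean zero, so Wirtinger's inequalities give $\|\phi''\|\ge\pi\|\phi'\|$ and $\|\phi'\|\ge\frac\pi2\|\phi\|$. For $\omega=\phi''-\eta^2\phi$ it follows that
$$\|\omega\|^2=\|\phi''\|^2+2\eta^2\|\phi'\|^2+\eta^4\|\phi\|^2\ge\max\big(\tfrac{\pi^3}2,\,2\sqrt2\,\eta^3\big)\|\phi\|\|\phi'\|.$$
Therefore
$$|k|\|\phi\|\|\phi'\|\le0.98\,\nu\|\omega\|^2\qquad\text{if $\xi$ is viscous.} \tag{4.1}$$

For the other frequencies we use the following published facts about
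$$A_0(\zeta)=\int_{e^{i\pi/6}\zeta}^\infty \operatorname{Ai}(t)\,dt.$$
They come from [10] and [4], and are collected in [3, Lemmas B.1 and B.2].

> There is $\delta_0>0$ such that $A_0$ has no zeros in $\operatorname{Im}\zeta\le\delta_0$. In this half-plane, $|A_0'/A_0|\lesssim1+|\zeta|^{1/2}\lesssim-\operatorname{Re}(A_0'/A_0)$. The supremum of $\operatorname{Re}(A_0'/A_0)$ over $\operatorname{Im}\zeta\le\delta$ is continuous in $\delta\in[0,\delta_0]$ and equals $-0.4843\ldots$ at $\delta=0$.

We take $c_0$ so small that $2c_0\le\delta_0$ and $\operatorname{Re}(A_0'/A_0)\le-0.48$ for $\operatorname{Im}\zeta\le2c_0$. Let
$$e_\pm(y)=\frac{\sinh\eta(1\pm y)}{\sinh2\eta}.$$

**Lemma 3.** *Suppose $\xi$ is not viscous and $\operatorname{Re}s\ge0$. Every solution of $(A+s)W=0$ on $I$ satisfies*
$$\|W\|_{L^1}\lesssim\Big|\int_IWe_+\Big|+\Big|\int_IWe_-\Big| .$$

*Proof.* By conjugation we may assume $k>0$. Put $\kappa=(k/\nu)^{1/3}$ and $\beta=0.48\kappa$. The hypothesis implies $\beta\ge1.18$ and $\eta\le\frac32\beta$.

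Let $\zeta_0=-\kappa-i(s+\nu\eta^2-\lambda)/(\nu\kappa^2)$, so that $\operatorname{Im}\zeta_0\le2c_0$. Define
$$G_-(r)=A_0(\zeta_0+\kappa r)/A_0(\zeta_0),\qquad 0\le r\le 2.$$
Let $G_+$ be the complex conjugate of the same function with $s$ replaced by $\bar s$. By Airy's equation, $W_\pm(y)=-G_\pm'(1\mp y)$ solve $(A+s)W=0$. The quoted facts give
$$G_\pm(0)=1,\qquad |G_\pm(r)|\le e^{-\beta r},\qquad \|W_\pm\|_{L^1}\lesssim-\int_0^2\partial_r|G_\pm|\,dr\le1 .$$

Integration by parts yields
$$\int_IW_\pm e_\pm=1-\int_0^2G_\pm\frac{\eta\cosh\eta(2-r)}{\sinh2\eta}\,dr,\qquad \int_IW_\pm e_\mp=-G_\pm(2)+\int_0^2G_\pm\frac{\eta\cosh\eta r}{\sinh2\eta}\,dr .$$
Hence
$$\Big|\int W_\pm e_\pm\Big|-\Big|\int W_\pm e_\mp\Big|\ge1-e^{-2\beta}-\int_0^2e^{-\beta r}\frac{\eta\cosh\eta(1-r)}{\sinh\eta}\,dr=2e^{-\beta}\big(\sinh\beta-\mathcal I(\eta)\big), \tag{4.2}$$
where
$$\mathcal I(\eta)=\int_0^1\cosh(\beta r)\frac{\eta\cosh\eta r}{\sinh\eta}\,dr=\cosh\beta-\beta\int_0^1\sinh(\beta r)\frac{\sinh\eta r}{\sinh\eta}\,dr .$$
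For $0<r<1$, the quotient $\sinh(\eta r)/\sinh\eta$ decreases in $\eta$. So $\mathcal I$ increases, and
$$\frac{\mathcal I(\eta)}{\sinh\beta}\le\frac{\mathcal I(3\beta/2)}{\sinh\beta}=1.8\coth\beta-1.2\coth\tfrac{3\beta}2\le1.8\cdot1.21-1.2<0.98 .$$
Thus (4.2) is at least $0.01$. For $W=c_+W_++c_-W_-$ we conclude that
$$\Big|\int We_+\Big|+\Big|\int We_-\Big|\ge0.01\,(|c_+|+|c_-|).$$
In particular $W_\pm$ form a basis of solutions, and the lemma follows. ∎

### 4.2 The main linear estimate

Define
$$m=\min(1,\nu^{2/3}N^2),\qquad \chi=1+\mathbf 1_{\eta<1}\frac{|kl|}{m\eta^2}.$$
In the channel $\chi\equiv1$. Since $m\ge\min(1,|k|^{2/3})$, we have
$$|k|\le m\Lambda,\qquad |k|\le\nu^{1/3}m\Lambda N,\qquad \chi\lesssim m^{-1},\qquad |l|\chi\lesssim\Lambda . \tag{4.3}$$

For a vector $g$ write $g^\flat=(mg_1,g_2,g_3/\chi)$. We will split $P$ into a rough part $P^r$ and a smooth part $P^s$. For a quadruple $(V,\theta,P^r,P^s)$, put
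$$\begin{aligned}a(\xi)={}&\Lambda\|V^\flat\|_X+\nu N^3\|\theta\|_X+\nu N^2\|\theta'\|_X\\&+\frac{\Lambda}{\nu^{1/2}N}\|(P^r)^\flat\|_{L^2L^2}+\Big(\frac\Lambda{\nu N^3}\Big)^{1/2}\|(P^s)^\flat\|_{L^2H}.\end{aligned} \tag{4.4}$$

**Proposition 4.** *Consider (2.3) at frequency $\xi$, with given $f\in L^2L^2$ and divergence-free $u^0\in H^1_0$. Its solution admits a splitting $P=P^r+P^s$, linear in $(u^0,f)$, such that*
$$a(\xi)\lesssim d:=\|u^0\|_H+\nu^{-1/2}\|(mf_1,f_2,f_3)\|_{\mathcal F}.$$

*Proof.* The field $w=V+\theta e_1$ solves the linearized Navier–Stokes system
$$(\partial_t+A)w+w_2e_1+P=f,\qquad \operatorname{div}w=0,\qquad w(t,\pm1)=0.$$
Its generator is a bounded perturbation of the Stokes operator at frequency $\xi$. It therefore has compact resolvent and generates an analytic semigroup. This determines $w$ and $P$, and then $\theta$ and $V$.

For a vector $g$ put $g_\parallel=(kg_1+lg_3)/\eta$ and $g_\perp=(lg_1-kg_3)/\eta$. Let $v=(w_\parallel,w_2)$ and $\mathsf f=(f_\parallel,f_2)$. Then $v=(\phi',-i\eta\phi)$ with $\phi\in H^2_0$, and $\|v\|\simeq\|\phi\|_H$. The function $\omega=\phi''-\eta^2\phi$ satisfies
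$$(\partial_t+A)\omega=f_\parallel'-i\eta f_2,\qquad \int_I\omega e_\pm=0. \tag{4.5}$$
The energy inequality for $v$ is
$$\tfrac12\tfrac d{dt}\|v\|^2+\nu\|\omega\|^2\le\lambda\|v\|^2+|k|\|\phi\|\|\phi'\|+\|\mathsf f\|\|v\| . \tag{4.6}$$
Set $E=\Lambda^{-1}\big(\|v(0)\|_H+\nu^{-1/2}\|\mathsf f\|_{\mathcal F}\big)$. By (3.1), $\|\mathsf f\|_{L^2L^2}\le\nu^{1/2}NE$.

*Step 1: the bound*
$$\|v\|_{L^2L^2}\lesssim\big(\Lambda/(\nu N^3)\big)^{1/2}E. \tag{4.7}$$
For viscous $\xi$ this follows from (4.1), (4.6) and $\|\omega\|\gtrsim\Lambda\|v\|$, provided $c_0$ is small.

For other $\xi$, Lemma 3 and (4.5) exclude eigenvalues with $\operatorname{Re}s\ge0$. So the semigroup governing $v$ is exponentially stable, and we may take Laplace transforms on $i\mathbb R$. Let $\omega_D$ solve the differential equation in (4.5) with Dirichlet conditions and initial value $\omega(0)$.

The transform of $\omega-\omega_D$ solves $(A+s)W=0$. Its moments against $e_\pm$ are those of the transform of $-\omega_D$. We have $\|W\|_{H^*}\lesssim\Lambda^{-1/2}\|W\|_{L^1}$ and $\|e_\pm\|_H\lesssim\Lambda^{1/2}$. Since $\|v\|^2=-\langle\omega,\phi\rangle$, Lemma 3 and Plancherel's theorem give
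$$\|v\|_{L^2L^2}\lesssim\|\omega\|_{L^2H^*}\lesssim\|\omega_D\|_{L^2H^*}.$$

Given $h\in L^2(0,T;H)$, solve $(-\partial_t+A^*)g=h$ with Dirichlet conditions and $g(T)=0$. Lemma 2, with time and $k$ reversed, gives
$$\begin{aligned}\Big|\int_0^T\langle\omega_D,h\rangle\,dt\Big|&=\Big|\langle\omega(0),g(0)\rangle+\int_0^T\langle f_\parallel'-i\eta f_2,g\rangle\,dt\Big|\\&\lesssim\Lambda E\|g\|_X\lesssim\Lambda E(\nu N^3\Lambda)^{-1/2}\|h\|_{L^2H}.\end{aligned}$$
Here the derivative is moved onto $g$ for the part $\mathsf f^a$, and left in place for $\mathsf f^b$. This proves (4.7).

Integrating (4.6) now gives $\nu^{1/2}\|\omega\|_{L^2L^2}\lesssim E$. Maximal regularity for the Stokes operator shows that $\|v\|_X$ is finite.

*Step 2: the pressure and $\|v\|_X$.* Let $Q$ be the orthogonal projection of $L^2(I)^3$ onto $\{\nabla\zeta:\zeta\in H^1\}$. It depends only on the components $g_\parallel,g_2$, and $(Qg)_\perp=0$. If $Qg=\nabla\zeta$, testing with the gradient of $\zeta-\frac12\int_I\zeta$ gives
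$$\|(Qg)_2\|\lesssim\|g_2\|+\min(1,\eta)\|g_\parallel\|. \tag{4.8}$$

Projecting the equation for $w$, we find $P=P^r+P^s$, where $P^r=Q(f+\nu\Delta w)$ and $P^s=\nabla p^s$, with
$$-\Delta p^s=2ikw_2,\qquad (p^s)'(\pm1)=0 .$$
Testing with $p^s$ gives $\|P^s\|\le2|k|\|\phi\|$. The equation then gives $\|(p^s)''\|\lesssim|k|\eta\|\phi\|$. Since $P^s_2$ vanishes on the walls,
$$\|P^s\|_H\lesssim|k|\|v\|,\qquad \|P_2^s\|_H\lesssim\min(1,\eta)|k|\|v\| .$$

Next, $\Delta v=(\omega',-i\eta\omega)$, so $\langle\Delta w,\nabla\zeta\rangle=-i\eta\,\omega\bar\zeta\,\big|_{-1}^1$. Also $\eta\|\zeta\|_{L^\infty}\lesssim\Lambda^{1/2}\|\nabla\zeta\|$. For any $\delta>0$, interpolation therefore gives
$$\|Q\Delta w\|\le C\Lambda^{1/2}\|\omega\|_{L^\infty}\le\delta[v]+C_\delta\Lambda\|\omega\|.$$

Apply Lemma 2 to $v$ with
$$h^a=\mathsf f-(P^r_\parallel,P^r_2),\qquad h^b=-(P^s_\parallel+kw_2/\eta,\;P^s_2).$$
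Here $\|h^b\|_H\lesssim|k|\|v\|$. By Step 1, $\|v\|_X\le C\delta\|v\|_X+C_\delta E$. Taking $\delta$ small, we obtain
$$\|v\|_X+\nu^{-1/2}N^{-1}\|P^r\|_{L^2L^2}+(\nu N^3\Lambda)^{-1/2}\|P^s\|_{L^2H}\lesssim E. \tag{4.9}$$
The components $w_2,P^r_2,P^s_2$ satisfy (4.9) with $E$ replaced by $\min(1,\eta)E+d/\Lambda$. This follows from $\|\phi\|_X\lesssim\|\phi'\|_X$, (4.8) and the bound on $P_2^s$.

*Step 3: the function $\theta$.* We have $(\partial_t+A)\theta=-w_2$ and $\|w_2\|_H\lesssim\eta\|v\|$. Lemma 2 and (4.7) give $\nu N^3\|\theta\|_X\lesssim\eta E$.

Since $w_2+iky\theta\in L^2H^1_0$, regularity for the heat equation gives $\theta\in C_tH^2\cap L^2H^3$, with $\theta''=0$ on the walls. Moreover $(\partial_t+A)\theta''=-w_2''-2ik\theta'$. Hence
$$\tfrac12\tfrac d{dt}\|\theta''\|^2+\nu\|\theta'''\|^2\le\lambda\|\theta''\|^2+\big(\|w_2'\|+2|k|\|\theta\|\big)\|\theta'''\| .$$
It follows that
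$$\|\theta''\|_{L^\infty L^2}+\nu^{1/2}\|\theta'''\|_{L^2L^2}\lesssim N^2\|\theta\|_X+\nu^{-1/2}\|w_2'\|_{L^2L^2}.$$
Therefore
$$\nu N^3\|\theta\|_X+\nu N^2\|\theta'\|_X\lesssim\eta E. \tag{4.10}$$

*Step 4: the weights.* Since $V_\parallel=w_\parallel-k\theta/\eta$, (4.9) and (4.10) give $\|V_\parallel\|_X\lesssim E$. The perpendicular component solves $(\partial_t+A)V_\perp=f_\perp$, which has no lift-up term. By the definition of $E$, and by Lemma 2 with (3.1),
$$E\lesssim\Big(1+\frac{|k|}{m\eta}\Big)\frac d\Lambda,\qquad \|V_\perp\|_X\lesssim\Big(1+\frac{|l|}{m\eta}\Big)\frac d\Lambda .$$
Using (4.3), we deduce
$$mE+m\|V_\perp\|_X+\min(1,\eta)E\lesssim\frac d\Lambda,\qquad \frac{|l|}\eta E+\frac{|k|}\eta\|V_\perp\|_X\lesssim\frac{\chi d}\Lambda .$$
Finally, $g_1=(kg_\parallel+lg_\perp)/\eta$ and $g_3=(lg_\parallel-kg_\perp)/\eta$ for every vector $g$. Applying this to $V$, $P^r$ and $P^s$ bounds every term of (4.4). ∎

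## 5. Nonlinear estimates

Let $\mathcal X$ be the Banach space of real quadruples $\mathbf U=(V,\theta,P^r,P^s)$ with norm $\|\Lambda a\|_{L^2_\xi}$. Here $a$ is given by (4.4) applied to $\hat{\mathbf U}$. Define $f(\mathbf U)$ by (2.1) and (2.4), with $P=P^r+P^s$. Put
$$\|f\|_{\mathcal Z}=\big\|\Lambda\|(m\hat f_1,\hat f_2,\hat f_3)\|_{\mathcal F}\big\|_{L^2_\xi},\qquad \|F\|_{Z_\alpha}=\big\|m^\alpha\Lambda\|\hat F\|_{L^2L^2}\big\|_{L^2_\xi}\quad(0\le\alpha\le1).$$
Then $\|f\|_{\mathcal Z}\lesssim\|f_1\|_{Z_1}+\|(f_2,f_3)\|_{Z_0}$. Let $\rho=(\log(e/\nu))^{1/2}$.

**Proposition 5.** *If $\nu^{-5/6}\rho R$ is sufficiently small, then on the ball of radius $R$ in $\mathcal X$,*
$$\nu^{-1/2}\|f(\mathbf U)-f(\tilde{\mathbf U})\|_{\mathcal Z}\lesssim\nu^{-5/6}\rho R\,\|\mathbf U-\tilde{\mathbf U}\|_{\mathcal X}.$$

The proof occupies the rest of this section. Fix $\mathbf U$ in this ball.

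### 5.1 Weights

We have $n\lesssim\nu^{-1/3}\Lambda^{1/3}$ and $N\lesssim\nu^{-1/3}\Lambda$. Treating the cases $m<1$ and $m=1$ separately gives
$$m^{-1/2}N\lesssim\nu^{-1/3}\Lambda,\qquad n^{3/2}N^{1/2}\lesssim\nu^{-2/3}m\Lambda,\qquad m\ge\nu^{2/3}. \tag{5.1}$$

In a product, write $\xi=\xi_1+\xi_2$. Subscripts $1,2$ on a weight denote evaluation at $\xi_1,\xi_2$. Subscripts $+$ and $-$ denote the larger and the smaller of these two values.

The weights $\Lambda$, $N$ and $\lambda$ are subadditive. In particular $m(\xi)\le4m_+$, and the time weight in a product contributes a factor $e^{(\lambda-\lambda_1-\lambda_2)t}\le1$. Also $m_+/m_-\le(N_+/N_-)^2$. Put
$$\mu=\max\big(m_2^{-1/4},\,m_1/m_2\big),\qquad \delta=\min(1,N_2/N_1).$$
Then $\mu\delta\le m_2^{-1/2}$ and $\mu\delta^{3/2}\le m_2^{-1/4}$. By (5.1),
$$\mu\delta N_2/\Lambda_2\lesssim\nu^{-1/3},\qquad \mu\delta^{3/2}\le\nu^{-1/6}. \tag{5.2}$$

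**Lemma 6.** *For nonnegative functions $g,h$ of $\xi$,*
$$\Big\|\Lambda(\xi)\int n_-^{-3/2}g(\xi_1)h(\xi-\xi_1)\,d\xi_1\Big\|_{L^2_\xi}\lesssim\nu^{1/2}\rho\,\|\Lambda g\|_{L^2}\|\Lambda h\|_{L^2}.$$
*The bound remains true with one extra factor $\chi_rm_r^{1/4}$ in the integrand, where $r=1$ or $2$.*

*Proof.* By $\Lambda\le\Lambda_1+\Lambda_2$ and Cauchy–Schwarz, it suffices to show
$$\sup_\xi\int\Lambda_i^{-2}n_j^{-3}\big(1+(\chi_r-1)^2m_r^{1/2}\big)\,d\xi_1\lesssim\nu\rho^2\qquad(i,j,r\in\{1,2\}).$$
We have $\int\Lambda^{-2}dl\lesssim(1+|k|)^{-1}$. The term containing $\chi-1$ occurs only in the layer, where
$$\int(\chi-1)^2m^{1/2}\,dl\le\mathbf 1_{|k|<1}\int_{\mathbb R}\frac{|k|}{k^2+l^2}\,dl=\pi\,\mathbf 1_{|k|<1}. \tag{5.3}$$
Since $n^{-3}=\nu/(\nu+|k|)$, the claim reduces to
$$\sup_{k_0}\int_{\mathbb R}\frac{dk}{(\nu+|k|)(1+|k-k_0|)}\lesssim\log(e/\nu).$$
This follows by direct integration on $|k|\le1$ and by Cauchy–Schwarz on $|k|>1$. ∎

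### 5.2 Two product rules

Say that $F$ has *size* $\sigma_F$ if $\|\hat F(\xi)\|_X\lesssim\sigma_F(\xi)a(\xi)$. From (4.3) and (4.4) we read off the following sizes.

| Function | Size |
|---|---|
| any component of $V$ | $1/(m\Lambda)$ |
| $V_2,\ V_3$ | $\chi/\Lambda$ |
| $\partial_xV_1,\ \partial_zV_2,\ \partial_zV_3$ | $1$ |
| $b$ | $1/(\nu N^2)$ |
| $b_1$ | $m/(\nu N^2)$ |

In each product below, at most one factor is estimated with $\chi$. By Lemma 6, we may replace that $\chi$ by $m^{-1/4}$.

If $\|g\|_X\le1$, the definition of $X$ and interpolation give
$$\|\nabla^ig\|_{L^2L^2}\lesssim\nu^{-1/2}N^{i-1}\ \ (i\le2),\qquad \|\nabla^ig\|_{L^\infty L^2}\lesssim N^i\ \ (i\le1),$$
$$\|g\|_{L^\infty L^\infty}+\nu^{1/2}\|\nabla g\|_{L^2L^\infty}\lesssim N^{1/2}.$$
For $i+j\le2$, Hölder's inequality then gives
$$\|\nabla^i\hat F(\xi_1)\,\nabla^j\hat G(\xi_2)\|_{L^2L^2}\lesssim\nu^{-1/2}N_-^{1/2}N_+^{i+j-1}\|\hat F(\xi_1)\|_X\|\hat G(\xi_2)\|_X .$$
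To see this, put the factor with the smaller $N$ in $L^\infty_y$, unless it carries two derivatives. In that case put the other factor in $L^\infty L^\infty$.

Let $\Gamma=n_-^{3/2}N_-^{1/2}$, so that $\Gamma\le N_-^2$ and $\Gamma\lesssim\nu^{-2/3}m_1\Lambda_1$. Lemma 6 yields
$$\|\nabla^iF\,\nabla^jG\|_{Z_\alpha}\lesssim\rho R^2\sup_{\xi_1,\xi_2}\Big(m_+^\alpha\,\sigma_F(\xi_1)\,\sigma_G(\xi_2)\,\Gamma N_+^{i+j-1}\Big), \tag{I}$$
$$\|FG\|_{Z_\alpha}\lesssim\nu^{1/2}\rho R\,\|G\|_{Z_\beta}\sup_{\xi_1,\xi_2}\Big(m_+^\alpha m_2^{-\beta}\,\sigma_F(\xi_1)\,n_-^{3/2}N_1^{1/2}\Big). \tag{II}$$
We call the expressions under the suprema *symbols*.

### 5.3 Quadratic terms without pressure

The next table applies (I), with the first factor at $\xi_1$. Any prefactor $\nu$ is included in the symbol. Here $j\in\{2,3\}$ and $0\le i\le2$.

| Product | Space | Bound on the symbol, up to a constant |
|---|---|---|
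| $V_1\,\partial_xV$ | $Z_0$ | $\nu^{-2/3}\lvert k_2\rvert/(m_2\Lambda_2N_2)$ |
| $V_3\,\partial_xV_1,\ \ V_3\,\partial_zV_j$ | $Z_0$ | $m_1^{-1/4}N_1/\Lambda_1$ |
| $V_3\,\partial_zV_1$ | $Z_1$ | $m_1^{-1/4}N_1/\Lambda_1$ |
| $(\partial_zV_3)\,V_1$ | $Z_1$ | $\mu\delta N_2/\Lambda_2$ |
| $\nu\nabla^ib\,\nabla^{2-i}V_j,\ \ \nu\nabla^ib_1\nabla^{2-i}V_1$ | $Z_0$ | $\mu\delta N_2/\Lambda_2$ |
| $\nu\nabla^ib\,\nabla^{2-i}V_1$ | $Z_1$ | $\mu\delta N_2/\Lambda_2$ |
| $\nu b\,\nabla b$ | $Z_1$ | $m_+/(\nu N_+^2)$ |

Rows 3 to 6 use the relations
$$\frac{m_+}{m_2}\frac{N_-^2}{N_+}\le N_1,\qquad \frac{N_-^2}{N_+}\le\delta N_2,\qquad \frac{N_-^2N_+}{N_1^2}=\delta N_2 .$$
By (4.3), (5.1), (5.2) and the definition of $m$, every symbol in the table is $\lesssim\nu^{-1/3}$. So each listed product has norm $\lesssim\nu^{-1/3}\rho R^2$.

We also need
$$\|\nu\nabla b\nabla b\|_{Z_0}+\|V_1\partial_xb\|_{Z_0}+\|V_3\partial_zb\|_{Z_{1/4}}\lesssim\nu^{-1}\rho R^2. \tag{5.4}$$
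The three symbols are bounded by constant multiples of
$$\frac1{\nu N_+},\qquad \nu^{-2/3}\frac{|k_2|}{\nu N_2^3},\qquad \Big(\frac{m_+}{m_1}\Big)^{1/4}\frac{N_-}{\nu N_2}.$$
Each is at most $\nu^{-1}$. For the last one, use $(m_+/m_1)^{1/4}\le(N_2/N_-)^{1/2}$.

### 5.4 Multiplication operators

Rule (II) gives the following operator norms, up to constants:
$$\begin{array}{ll}
b:Z_0\to Z_0 & \nu^{-1/2}\rho R,\\
b:Z_1\to Z_1,\quad b_1:Z_1\to Z_0 & \nu^{-2/3}\rho R,\\
V:Z_0\to Z_0,\quad V_3:Z_{1/4}\to Z_0,\quad V_1:Z_{1/4}\to Z_1\quad & \nu^{-1/6}\rho R .
\end{array} \tag{5.5}$$

The first two lines follow from (5.2) and
$$\frac{n_-^{3/2}N_1^{1/2}}{\nu N_1^2}\le\nu^{-1}\delta^{3/2}. \tag{5.6}$$

For $V:Z_0\to Z_0$, the symbol is $\lesssim\nu^{-2/3}$ by (5.1). The same holds for $V_1:Z_{1/4}\to Z_1$ in the region $m_1\le m_2$. In the remaining cases the symbol is at most
$$\Lambda_1^{-1}\cdot n_1\cdot\big(m_1^{-1/4}N_1^{1/2}\big)\cdot\big(m_2^{-1/4}n_-^{1/2}\big).$$
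The last three factors are bounded by constant multiples of $\nu^{-1/3}\Lambda_1^{1/3}$, $\nu^{-1/6}\Lambda_1^{1/2}$ and $\nu^{-1/6}\Lambda_1^{1/6}$. For the last bound, use $n_-\le N_2$ if $m_2<1$, and $n_-\le n_1$ if $m_2=1$. So the symbol is again $\lesssim\nu^{-2/3}$, which proves (5.5).

### 5.5 Quadratic pressure terms

In the quadratic part of $f^P$, the component $P_1$ occurs only as $b_2P_1$ in $f_1$ and as $b_1P_1$ in $f_2$. Place $b$ at $\xi_1$ and $P$ at $\xi_2$. In every term, the weights $m$ and $\chi$ then contribute a factor $\lesssim\mu$.

By Lemma 6, a bound $Ka(\xi_1)a(\xi_2)$ on the weighted $\mathcal F$ norm of the integrand gives the bound $\rho R^2\sup(\nu^{1/2}n_-^{3/2}K)$ in $\mathcal Z$.

For $P^r$, put $\hat b$ in $L^\infty L^\infty$. By (4.4) and (5.6),
$$\nu^{1/2}n_-^{3/2}K\lesssim\mu\delta^{3/2}N_2/\Lambda_2 .$$

For $P^s$ in the region $N_2\le2N_1$, use
$$\|\hat b\hat P^s\|_{L^2L^2}\lesssim\Lambda_2^{-1/2}\|\hat b\|_X\|\hat P^s\|_{L^2H}.$$
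Since $n_-\le N_2$, this gives
$$\nu^{1/2}n_-^{3/2}K\lesssim\frac{\mu N_2^3}{N_1^2\Lambda_2}\lesssim\mu\delta N_2/\Lambda_2 .$$

For $P^s$ in the region $N_2>2N_1$, we have $N(\xi)\ge N_2/2$ and $\delta=1$. Here we use the second part of the $\mathcal F$ norm. The product rule and (3.1) give
$$\|\hat b\hat P^s\|_{L^2H}\lesssim\big(N_1\Lambda_2^{-1/2}+N_1^{1/2}\big)\|\hat b\|_X\|\hat P^s\|_{L^2H}.$$
Since $n_-\le N_1$, we obtain
$$\nu^{1/2}n_-^{3/2}K\lesssim\mu\Big(\frac{(N_1N_2)^{1/2}}{\Lambda_2}+\frac{N_2^{1/2}}{\Lambda_2^{1/2}}\Big)\lesssim\mu\delta N_2/\Lambda_2 .$$

By (5.2), the quadratic part of $f^P$ has $\mathcal Z$ norm $\lesssim\nu^{-1/3}\rho R^2$.

### 5.6 Proof of Proposition 5

Substitute $q_h=V_h/J$ in (2.4), expand the derivatives, and use $\partial_zb_1=\partial_xb_3$. Apart from the terms of §5.5, each resulting term is a polynomial in $(b,J^{-1})$ times one of the following:

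1. a product from the table in §5.3, where the rows marked $Z_1$ occur only in $f_1$;
2. $b_1(\nu b\nabla b)$;
3. $V(\nu\nabla b\nabla b)$, $V(V_1\partial_xb)$ or $V_3(V_3\partial_zb)$;
4. $V_1(V_3\partial_zb)$, which occurs only in $f_1$;
5. $b\,b\,P_2$.

By (5.5) and the series $J^{-1}=\sum_{j\ge0}b_2^j$, the polynomial coefficients act boundedly on $Z_0$ and on $Z_1$.

Types 1 and 2 contribute $\lesssim\nu^{-1/3}\rho R^2$, by §5.3 and (5.5). Types 3 and 4 contribute $\lesssim\nu^{-7/6}\rho^2R^3$, by (5.4) and (5.5). For type 5, (4.4) and $\nu N^3\lesssim\Lambda^3$ give $\|P_2\|_{Z_0}\lesssim R$, so the contribution is $\lesssim\nu^{-1}\rho^2R^3$. Altogether,
$$\nu^{-1/2}\|f(\mathbf U)\|_{\mathcal Z}\lesssim\Big(\nu^{-5/6}\rho R+(\nu^{-5/6}\rho R)^2\Big)R .$$

All the estimates are multilinear, so they hold when the factors come from different elements of $\mathcal X$. Expand $J^{-1}$ and telescope each monomial in $f(\mathbf U)-f(\tilde{\mathbf U})$. The resulting series converges because each extra factor $b$ costs at most $C\nu^{-2/3}\rho R\ll1$. This gives the Lipschitz bound. ∎

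## 6. Proof of the theorem

**The fixed point.** Map $\mathbf U$ to the solution given by Proposition 4 with data $u^0$ and force $f(\mathbf U)$. This map preserves real-valuedness. We have $f(0)=0$ and $\big\|\Lambda\|\hat u^0\|_H\big\|_{L^2_\xi}\lesssim\varepsilon$.

By Propositions 4 and 5, the map is a contraction on the ball of radius $R=C\varepsilon$ in $\mathcal X$ when $\nu^{-5/6}\rho\,\varepsilon\le c$. Its fixed point solves (2.3)–(2.4). The field $P$ is orthogonal to solenoidal test fields, so it is a gradient.

**Pointwise bounds.** If $F$ has size $\sigma$, then Fourier inversion and Cauchy–Schwarz give
$$\|F(t)\|_{L^\infty(\Omega)}\lesssim R\Big(\int N\sigma^2\Lambda^{-2}e^{-2\lambda t}\,d\xi\Big)^{1/2}. \tag{6.1}$$
For $\theta$, $b$ and $V$, the quantity $N\sigma^2$ is bounded by constant multiples of $\nu^{-2}n^{-5}$, $\nu^{-2}n^{-3}$ and $\nu^{-4/3}n^{-3}$ respectively. The last bound uses (5.1). Moreover,
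$$\int n^{-5}\Lambda^{-2}d\xi\lesssim\nu,\qquad \int n^{-3}\Lambda^{-2}d\xi\lesssim\nu\rho^2.$$
Hence
$$\nu^{1/2}\|\theta(t)\|_{L^\infty}+\nu^{1/2}\rho^{-1}\|b(t)\|_{L^\infty}+\nu^{1/6}\rho^{-1}\|V(t)\|_{L^\infty}\lesssim Re^{-c_0\nu t}. \tag{6.2}$$
These functions are continuous, and $|b|\le\frac12$ for small $c$. So $\Phi_t(x,y,z)=(x,y-\theta,z)$ is a $C^1$ diffeomorphism of $\overline\Omega$ that fixes the walls, and $\Phi_0$ is the identity. Define
$$u(t)=(q+\theta e_1)(t)\circ\Phi_t^{-1}.$$

**Regularity and uniqueness.** In this paragraph constants may depend on $\nu$. By (4.4), $V$, $\theta$ and $b$ belong to $L^\infty_tH^1(\Omega)\cap L^2_tH^2(\Omega)$. Interpolation gives
$$\|\nabla\hat b\|_{L^4L^\infty}\lesssim N\|\hat b\|_X\lesssim a/\Lambda\in L^1_\xi.$$
Thus $\nabla b\in L^4_tL^\infty(\Omega)$, and also $\nabla b\in L^2_tL^\infty(\Omega)$ because of the exponential weight. The equations (2.3) give $\partial_tV,\partial_t\theta,\partial_tb\in L^2_tL^2(\Omega)$ and $\partial_t\theta\in L^2_tL^\infty(\Omega)$.

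These bounds and (6.2) justify the product and chain rules used in Section 2. They show that $u\in L^2_t(H^2\cap H^1_0)$, that $\partial_tu\in L^2_tL^2$, and that $u$ solves (1.1). In particular $u\in C_tH^1_0$. If $\tilde u$ is another strong solution, the energy estimate gives
$$\tfrac d{dt}\|u-\tilde u\|_{L^2}^2\lesssim\big(1+\|u\|_{L^\infty}^2\big)\|u-\tilde u\|_{L^2}^2,$$
so $\tilde u=u$.

**The stated estimates.** The bound on $\|u\|_{L^\infty}$ follows from (6.2), because $|q|\lesssim|V|$ and $\nu^{-1/6}\rho\lesssim\nu^{-1/2}$. The $L^2$ bound follows because $V$ and $\theta$ have size $\lesssim\nu^{-1}$ and $J\simeq1$.

For $\sigma=\chi/\Lambda$, (5.1) and (5.3) give
$$\int N\sigma^2\Lambda^{-2}\,dl\lesssim\nu^{-1/3}\int m^{1/2}\chi^2\Lambda^{-3}\,dl\lesssim\frac{\nu^{-1/3}}{1+k^2}.$$
Since $2\lambda\ge c_0\nu+c_0(\nu k^2)^{1/3}$, (6.1) yields
$$\|(V_2,V_3)(t)\|_{L^\infty}\lesssim\nu^{-1/6}(1+\nu^{1/3}t)^{-3/4}e^{-c_0\nu t/2}R. \tag{6.3}$$

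The function $b_1$ has size $|k|/(\nu N^3)\le\nu^{-1/2}/\Lambda$. So it satisfies (6.3) with an extra factor $\nu^{-1/2}$. By (6.2), $\|V_1\|_{L^\infty}\lesssim\nu^{2/3}$, and hence $b_1V_1$ satisfies (6.3). Therefore so do
$$q_3=V_3/J\qquad\text{and}\qquad q_2=V_2-(b_1V_1+b_3V_3)/J.$$
These are $u_3\circ\Phi_t$ and $u_2\circ\Phi_t$. The theorem is proved. ∎
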